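\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathptmx}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bff}{\mathbf{f}}
\DeclareMathOperator{\ddc}{dd^c}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Jac}{Jac}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
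\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\title[Uniform relative Manin--Mumford]{Uniform relative Manin--Mumford for families of plane polynomial automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be an algebraic family of plane polynomial automorphisms of H\'enon type over a complex curve, and let $\sigma$ be a marked point. Assume that the pair is neither isotrivial nor periodic.

First, we prove that $\sigma$ is periodic at infinitely many parameters if and only if two conditions hold: $\sigma$ is fixed by an involution reversing an iterate of $f$, and some involution reversing an iterate of $f$ has a curve of fixed points. Over $\Qbar$, the first condition alone characterizes the existence of a sequence of distinct parameters along which the canonical height tends to zero.

Second, we show that in all other cases the number of periodic, respectively small, parameters is bounded in terms of degrees only. In particular, we obtain a uniform version of the dynamical Manin--Mumford conjecture of Dujardin and Favre.
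\end{abstract}

\maketitle

\section{Introduction}

\subsection{Marked points and relative Manin--Mumford}

\subsubsection{Background and motivation}
Being periodic of a given period imposes two conditions on a point of the plane. One therefore expects a point moving with one parameter to be periodic only finitely often, unless there is a structural reason. For abelian schemes, the corresponding principle is the relative Manin--Mumford theorem of Gao and Habegger \cite{GH}.

A polynomial automorphism $f$ of $\A^2$ is \emph{of H\'enon type} if its dynamical degree $d=\lim(\deg f^n)^{1/n}$ exceeds $1$. For such maps Dujardin and Favre \cite{DF} found one structural reason, namely time reversal. They conjectured that an irreducible curve containing infinitely many periodic points of a single map is the fixed curve of an involution conjugating an iterate to its inverse. Gauthier and Zhang \cite{GZ} have recently proved this conjecture.

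The problem in which the map also moves was raised by Hsia and Kawaguchi \cite[Question F]{HK}. Over number fields, Y.~Zhang \cite[Theorem 1.1]{Zh} proved finiteness when the Jacobian is a constant of modulus different from $1$. When the Jacobian is only assumed not to be a constant root of unity, he reduced the problem to neutral periodic points \cite[Theorem 1.2]{Zh}, and he suggested that finiteness should still hold. We solve the problem over $\C$, with no assumption on the Jacobian.

\subsubsection{Setting and main results}
Let $\Lambda$ be a smooth irreducible complex quasi-projective curve and let $F=\C(\Lambda)$. A \emph{pair over $\Lambda$} consists of an automorphism $f$ of $\A^2_F$ of H\'enon type and a marked point $\sigma\in\A^2(F)$. We ignore the finitely many parameters at which these do not specialize. The pair is \emph{isotrivial} if it is conjugate over $\overline F$ to a pair defined over $\C$. It is \emph{periodic} if $f^n(\sigma)=\sigma$ for some $n\geq1$.

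A \emph{reversing involution} of $f$ is an involution $\tau$ of $\A^2_{\overline F}$ such that $\tau f^k\tau=f^{-k}$ for some $k\geq1$. An involution is conjugate either to $-\mathrm{id}$ or to $(x,y)\mapsto(y,x)$. In the second case we call it a \emph{reflection}. We say that $(f,\sigma)$ is
\begin{itemize}
\item \emph{symmetric} if $\sigma$ is fixed by a reversing involution of $f$;
\item \emph{special} if it is periodic, or if it is symmetric and $f$ has a reversing reflection (which need not fix $\sigma$).
\end{itemize}

\begin{thm}\label{MainMM}
Let $(f,\sigma)$ be a non-isotrivial pair over a complex curve $\Lambda$. Then $\sigma(t)$ is periodic for $f_t$ for infinitely many $t\in\Lambda(\C)$ if and only if $(f,\sigma)$ is special.
\end{thm}

A reversing involution forces $\Jac(f)^{2k}=1$. Hence a non-periodic marked point has finitely many periodic parameters whenever the Jacobian is not a constant root of unity. This contains \cite[Theorems 1.1 and 1.2]{Zh}. The case of Theorem~\ref{MainMM} in which $f$ is constant is the theorem of \cite{GZ}.

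For $f$ and $z$ defined over $\Qbar$, let $\hat h^\pm_f(z)=\limsup d^{-n}h(f^{\pm n}(z))$ and $\hat h_f=\hat h_f^++\hat h_f^-$ be Kawaguchi's canonical heights \cite{Ka}.

\begin{thm}\label{MainBog}
Let $(f,\sigma)$ be a non-isotrivial pair over $\Lambda$, all defined over $\Qbar$. There are pairwise distinct $t_j\in\Lambda(\Qbar)$ with $\hat h_{f_{t_j}}(\sigma(t_j))\to0$ if and only if $(f,\sigma)$ is periodic or symmetric.
\end{thm}

For constant $f$ the two exceptional classes coincide. In families they do not.

\begin{ex}\label{example}
Fix $\zeta\in\Qbar$ and set
\[
\tau_t(x,y)=(y^2+t-x,\,-y),\qquad \rho_t(x,y)=(-x,\,x^2+\zeta t-y).
\]
Let $f=\rho\tau$ and $\sigma(t)=(t/2,0)$. This pair is symmetric for every $\zeta$, so it has a sequence of parameters as in Theorem~\ref{MainBog}. It has infinitely many periodic parameters if and only if $\zeta^3=1$. See Sect.~\ref{sect:example}.
\end{ex}

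We also treat two marked points, a problem raised in \cite[Question H(2)]{HK}. Two pairs $(f,a)$ and $(g,b)$ are \emph{related} if there are integers $k,l\geq1$ and a polynomial automorphism $\varphi$, over an algebraic closure of the base field, with
\[
\varphi f^k=g^l\varphi\qquad\text{and}\qquad\varphi(a)=b.
\]

\begin{thm}\label{MainTwo}
Let $(f,a)$ and $(g,b)$ be unrelated pairs over $\Lambda$, neither of them isotrivial or periodic. Then $a(t)$ and $b(t)$ are both periodic for only finitely many $t\in\Lambda(\C)$. If everything is defined over $\Qbar$, there is $\varepsilon>0$ such that $\hat h^+_{f_t}(a(t))+\hat h^+_{g_t}(b(t))>\varepsilon$ for all but finitely many $t\in\Lambda(\Qbar)$.
\end{thm}

\subsection{Families of curves and uniform bounds}
By Friedland and Milnor \cite{FM}, every map of H\'enon type is conjugate to one in \emph{normal form}
\[
f=h_q\circ\dots\circ h_1,\qquad h_i(x,y)=(y,\,p_i(y)-\delta_ix),
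\]
where $\delta_i\neq0$ and $p_i$ is monic of degree $d_i\geq2$ with no term of degree $d_i-1$. Fix $(d_1,\dots,d_q)$. Let $c=(c_1,\dots,c_N)$ be the list of the $\delta_i$ and the free coefficients of the $p_i$. It ranges over an open set $\Hc\subset\A^N$. We put $\Pc=\Hc\times\A^2$.

An irreducible curve $X\subset\Pc$ carries a tautological pair. We call $X$ periodic, symmetric or special when this pair is. If $X$ is defined over $\Qbar$, we let $h(X)$ be the Weil height of the Chow point of its closure in $\PP^{N+2}$.

\begin{thm}\label{MainUniform}
There are $B$ and $\varepsilon>0$, depending only on $(d_1,\dots,d_q)$ and $D$, such that the following hold for every irreducible complex curve $X\subset\Pc$ of degree at most $D$.
\begin{enumerate}
\item If $X$ is not special, then $z$ is $f$-periodic for at most $B$ points $(f,z)\in X(\C)$.
\item If $X$ is defined over $\Qbar$ and is neither periodic nor symmetric, then
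\[
\#\big\{(f,z)\in X(\Qbar)\mid \hat h_f(z)\leq\varepsilon\max\{1,h(X)\}\big\}\leq B.
\]
\end{enumerate}
\end{thm}

By Theorems~\ref{MainMM} and~\ref{MainBog}, every excluded curve is a true exception. The curves $\{f\}\times C$ give a uniform form of the Dujardin--Favre conjecture.

\begin{cor}\label{MainCurve}
For all $D\geq1$ there is $B(D)$ with the following property. Let $f$ be an automorphism of $\C^2$ of H\'enon type and $C\subset\C^2$ an irreducible curve, both of degree at most $D$. Then either $C$ is the fixed curve of a reversing reflection of $f$, or $C$ contains at most $B(D)$ periodic points of $f$.
\end{cor}

Earlier bounds of this kind concern a fixed map whose Jacobian is off the unit circle \cite[Theorem A$''$]{DF}, or a one-parameter family assumed to be non-degenerate \cite[Theorem 1.4]{Zh}. Our constants are not explicit.

\subsection{Strategy and other related works}
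To obtain uniformity we prove non-degeneracy on a fibered power and then apply the equidistribution theorem of Yuan and Zhang \cite{YZ}. This scheme comes from \cite{DGH,Ku}. It was used in dynamics in \cite{MS,DM}, and for H\'enon maps in \cite{Zh,AZ}. For recent uniform results on $(\PP^1)^n$, see \cite{DM2,JY}.

Gauthier and Zhang \cite{GZ} classify the invariant subvarieties of $f\times f^{-1}$. They then apply Xie's algebraization theorem \cite{Xie}, over the function field of the curve, to a multiplicative relation between B\"ottcher coordinates. We build on both ideas. Proposition~\ref{density} extends their classification to any number of factors. Lemma~\ref{lifting} is a variant of Xie's theorem, in the tradition of Mahler's method.

There are two main new ingredients. The first is Theorem~\ref{independence}: the \emph{derivatives} of the Green functions of unrelated pairs, in the point and in the coefficients of the map, satisfy no multilinear relation over $F$. It yields both the rigidity needed after equidistribution and the non-degeneracy needed before it. However, it requires a place where all the orbits escape, and when $f$ moves, the forward and backward orbits need not escape at the same place. The second ingredient, Lemma~\ref{common}, shows that such a place always exists in a two-dimensional family.

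\subsection{Outline}
Section~\ref{sect:henon} treats invariant subvarieties and Green functions. Section~\ref{sect:indep} proves the independence theorem. Section~\ref{sect:nondeg} deduces non-degeneracy, and Section~\ref{sect:equi} a uniform height gap. The main theorems are proved in Section~\ref{sect:proofs}.

\section{Invariant subvarieties and Green functions}\label{sect:henon}

\subsection{Notations}
Let $K$ be an algebraically closed field of characteristic zero. All the fields that occur below embed in $\C$, so we may quote results stated over $\C$. For $f$ of H\'enon type, let $\Gamma_f$ be the group of automorphisms $\varphi$ of $\A^2_K$ such that $\varphi f^k\varphi^{-1}=f^{\pm k}$ for some $k\geq1$. We use the following facts.
\begin{itemize}
\item[(F1)] The conjugacy to a normal form can be taken of degree bounded in terms of $\deg f$. A conjugacy class meets $\Hc$ in a finite set \cite[\S2]{FM}.
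\item[(F2)] The group $\Gamma_f$ acts with finite kernel on the axis of $f$ in the Bass--Serre tree of $\mathrm{Aut}(\A^2)$. Hence $\langle f\rangle$ has finite index in $\Gamma_f$ \cite[\S4]{La}; see also \cite{GM}.
\item[(F3)] Finite subgroups of $\mathrm{Aut}(\A^2)$ are linearizable \cite{Kam}.
\item[(F4)] The periodic points of $f$ are Zariski dense \cite{BLS}.
\end{itemize}
By (F2), $\Gamma_f$ has finitely many elements of each degree, so it does not grow when $K$ is enlarged. Relatedness is also unaffected by enlarging $K$, by the Nullstellensatz.

The automorphisms $\varphi$ conjugating a positive iterate of $f$ to a positive iterate of a given $g$ lie in one coset of $\Gamma_f$, and they satisfy $\varphi^{-1}g\varphi\in\Gamma_f$. With (F1), this shows that \emph{each point of $\Pc(K)$ is related to only countably many others}. In particular, a pair $\Lambda\to\Pc$ is isotrivial if and only if it is constant. We call it \emph{active} if it is neither constant nor periodic.

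Let $f\in\Hc(K)$, of degree $d=d_1\cdots d_q$. Extend $p_i,d_i,\delta_i$ periodically, and define polynomials $x_i$ for $i\in\Z$ by
\begin{equation}\label{rec}
x_0=x,\qquad x_1=y,\qquad x_{i+1}=p_i(x_i)-\delta_ix_{i-1}.
\end{equation}
Then $x_i\circ f=x_{i+q}$. For $i\geq1$, the polynomial $x_i$ equals $y^{e_i}$ plus terms of lower degree, where $e_i=d_1\cdots d_{i-1}$.

\subsection{Invariant subvarieties of products}
The first assertion below goes back to Bedford and Smillie \cite[Proposition 4.2]{BS}.

\begin{lem}\label{noinv}
Let $f,f_1,\dots,f_k$ be in normal form and let $\bff=f_1\times\dots\times f_k$.
\begin{enumerate}
\item If $Q\in K[x,y]$ is non-constant, then for some $n_0\geq0$ the top homogeneous part of $Q\circ f^{n_0}$ is $\gamma y^e$, with $\gamma\neq0$ and $e\geq1$. Hence $\deg (Q\circ f^n)\to\infty$.
\item The map $\bff$ has no invariant hypersurface.
\item If $\bff^*$ extends to an automorphism of a finite extension $L$ of $K(\A^{2k})$, then $L=K(\A^{2k})$.
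\end{enumerate}
\end{lem}

\begin{proof}
(1) Relation \eqref{rec} rewrites $x_i^{d_i}$ as a combination of monomials with fewer factors. So $Q$ is a linear combination of monomials $\prod x_i^{m_i}$ with $0\leq m_i<d_i$. After composing with an iterate of $f$, only indices $i\geq1$ occur. The top parts of the monomials are then the powers $y^{\sum m_ie_i}$, which are pairwise distinct.

(2) Suppose $Q\circ\bff$ is proportional to $Q$. The polynomials $Q(\,\cdot\,,z_2,\dots,z_k)$ span a finite-dimensional space stable under $f_1^*$. By (1) they are constant. The same holds for each factor, so $Q$ is constant.

(3) Consider the normalization of $\A^{2k}$ in $L$. Its branch locus is invariant, and is a hypersurface or empty by purity. By (2) it is empty, and $\A^{2k}$ is simply connected.
\end{proof}

\begin{prop}\label{density}
Let $(f_i,a_i)$, $1\leq i\leq k$, be non-periodic and pairwise unrelated pairs over $K$ in normal form. Put $\lambda_i=\deg f_i$ and
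\[
I_C=\{\bn\in\N^k\mid \max_i\lambda_i^{n_i}\leq C\min_i\lambda_i^{n_i}\}.
\]
For $C$ large, the points $\bff^{\bn}(a)=(f_i^{n_i}(a_i))_i$ with $\bn\in I_C$ are Zariski dense in $\A^{2k}$.
\end{prop}

\begin{proof}
Let $Z_C$ be the closure of these points. Fix $C\geq\max\lambda_i$ with $\dim Z_C$ maximal, so that $I_C$ is infinite. Let $W$ be a component of $Z_C$ of top dimension. Since $I_C+I_C\subset I_{C^2}$, each $\bff^{\bn}(W)$ with $\bn\in I_C$ is a component of $Z_{C^2}$. Infinitely many of them coincide, so $W$ is invariant under some $g_1\times\dots\times g_k$, where $g_i$ is a positive iterate of $f_i$. Moreover $W$ contains a point $\bff^{\bn}(a)$. Its coordinates are non-periodic, so $W$ dominates each factor by Lemma~\ref{noinv}(2).

Suppose $W\neq\A^{2k}$. Choose a minimal set of factors whose product is not dominated by $W$. After projecting, we may assume that it consists of all the factors; then $k\geq2$. As $W$ is not a hypersurface, $\dim W=2k-2$. By Lemma~\ref{noinv}(3), $W$ is the graph of a rational map $z_k=\psi(z_1,\dots,z_{k-1})$. The polar locus of $\psi$ is invariant, hence empty. In the same way $z_1$ is a polynomial function of the other coordinates on $W$. So $\psi_{z'}=\psi(\,\cdot\,,z')$ is an automorphism for each $z'=(z_2,\dots,z_{k-1})$.

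When $z'$ is periodic, $\psi_{z'}$ conjugates an iterate of $g_1$ to an iterate of $g_k$. These automorphisms lie in one coset of $\Gamma_{f_1}$ and have bounded degree, so there are finitely many of them. By (F4), $\psi$ does not depend on $z'$, and minimality gives $k=2$. Now $f_2^{-n_2}\psi f_1^{n_1}$ relates the two pairs, a contradiction.
\end{proof}

\begin{lem}\label{symrel}
A non-periodic pair $(f,a)$ is symmetric if and only if it is related to $(f^{-1},a)$.
\end{lem}

\begin{proof}
Suppose $\tau f^k=f^{-l}\tau$ and $\tau(a)=a$. Comparing dynamical degrees gives $k=l$. So $\tau^2$ commutes with $f^k$ and fixes the $f^k$-orbit of $a$ pointwise. This orbit is Zariski dense by Lemma~\ref{noinv}(2), hence $\tau^2=\mathrm{id}$. The converse is clear.
\end{proof}

\subsection{Green functions}\label{sect:green}
We recall the standard estimates (cf.\ \cite{BS,HO}), keeping track of the coefficients. Work over a field with an absolute value. Put $R=R(c)=4(1+\sum|c_j|)$ in the archimedean case and $R=\max\{1,|c_1|,\dots,|c_N|\}$ otherwise. Let
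\[
V^+=\{|y|\geq|x|,\ |y|>R\},\qquad U_i=x_{i+1}/x_i^{d_i}.
\]
If $(x_{i-1},x_i)\in V^+$, then $|U_i-1|\leq1/4$ in the archimedean case and $|U_i-1|<1$ otherwise, so $(x_i,x_{i+1})\in V^+$. If $(x_{i-1},x_i)\notin V^+$, then $|x_i|\leq\max\{|x_{i-1}|,R\}$. Hence
\begin{equation}\label{outside}
f^n(z)\notin V^+\ \Longrightarrow\ \|f^n(z)\|\leq\max\{\|z\|,R\}.
\end{equation}
Let $G(c,z)=\lim d^{-n}\log^+\|f^n(z)\|$ be the forward Green function. On $V^+$ it equals $\log|y|+\sum_{i\geq1}e_{i+1}^{-1}\log|U_i|$. At any point, $r_i=\max\{|x_{i-1}|,|x_i|,R\}$ satisfies $r_{i+1}\leq\frac54r_i^{d_i}$, without the factor $\frac54$ in the non-archimedean case. So $G\leq2\log\max\{\|z\|,R\}$. Distinguishing whether or not $f^n(z)\in V^+$, we get
\begin{equation}\label{approx}
\big|d^nG(c,z)-\log^+\|f^n(z)\|\big|\leq2\log\max\{\|z\|,R\}\qquad(n\geq0).
\end{equation}

Over $\C$, the function $G$ is continuous and plurisubharmonic on $\Pc(\C)$, and pluriharmonic where it is positive. On $V^+$ it is the real part of the logarithmic B\"ottcher coordinate
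\[
\Phi=\log y+\Psi,\qquad \Psi=\sum_{i\geq1}e_{i+1}^{-1}\log U_i .
\]
Put $w=(w_1,w_2)=(x/y,1/y)$. The series $\Psi$ makes sense for all $c\in\C^N$. It is bounded and holomorphic on $\{|w_1|<1,\ |w_2|R(c)<1\}$, and vanishes on $w_2=0$. By the Cauchy estimates, its Taylor coefficients in $w$ are entire functions of $c$ of polynomial growth. Thus $\Psi\in\C[c][[w]]$.

\subsection{Escaping places}\label{sect:escape}
Let $\overline\Lambda$ be the smooth compactification of $\Lambda$. For a tuple of elements of $F$, let $o_p\geq0$ be the largest order of pole of its entries at $p\in\overline\Lambda$, and let $\hgt=\sum_po_p$.

Let $\ba=(f,a)\in\Pc(F)$ and write $G_\ba=G\circ\ba$. We say that $\ba$ \emph{escapes at $p$} if $o_p(f^n(a))$ is unbounded for $n\geq0$. Apply Sect.~\ref{sect:green} to the absolute values of $F$. We find that $\hgt(f^n(a))=O(d^n)$, and that $\ba$ escapes at $p$ if and only if, for some $n\geq0$,
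\begin{equation}\label{escape}
\frac{x_{qn}(a)}{x_{qn+1}(a)},\quad\frac1{x_{qn+1}(a)},\quad\frac{c_j}{x_{qn+1}(a)}\ \ (1\leq j\leq N)\quad\text{all vanish at }p.
\end{equation}
In that case \eqref{escape} holds for all large $n$, and $o_p(f^n(a))=\alpha_pd^n$ for large $n$, with $\alpha_p\in\Q_{>0}$. Moreover $G_\ba=\alpha_p\log|t|^{-1}+O(1)$ in a local parameter $t$ at $p$. If $\ba$ does not escape at $p$, then $G_\ba=o(\log|t|^{-1})$ by \eqref{approx}.

The next lemma is a form of the geometric Northcott property of Gauthier and Vigny \cite{GV}. Proposition~\ref{density} gives a short proof.

\begin{lem}\label{northcott}
An active pair escapes at some point of $\overline\Lambda$.
\end{lem}

\begin{proof}
Otherwise the forward orbit of $a$ spans a finite-dimensional $\C$-subspace $V\subset F^2$. The periodic parameters are countable, and so is each relatedness class. Choose $t_1,\dots,t_k$ with $2k>\dim V$ such that the pairs $\ba(t_i)$ are non-periodic and pairwise unrelated. Their degrees are equal, so $I_C$ is a finite union of translates of the diagonal. By Proposition~\ref{density}, the orbit of $(a(t_i))_i$ under $\prod f_{t_i}$ is Zariski dense in $\C^{2k}$. But it lies in a linear image of $V$.
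\end{proof}

\section{Independence of the derivatives of Green functions}\label{sect:indep}

If $\ba\in\Pc(F)$ escapes at $p$, consider the row vector
\[
\nabla_\ba=\big(1,\ 2\partial_xG,\ 2\partial_yG,\ 2\partial_{c_1}G,\dots,2\partial_{c_N}G\big)\circ\ba
\]
of holomorphic functions on a punctured neighborhood of $p$.

\begin{thm}\label{independence}
Let $\ba_1,\dots,\ba_k$ be pairwise unrelated pairs over $\Lambda$ in normal form, possibly of different degrees, all escaping at the same point $p$. Then the entries of $\nabla_{\ba_1}\otimes\dots\otimes\nabla_{\ba_k}$ are linearly independent over $F$.
\end{thm}

We first prove a statement about power series, and then transfer it to their values.

\subsection{Functional independence}
Let $A=(1,\partial_x\Phi,\partial_y\Phi,\partial_{c_1}\Phi,\dots,\partial_{c_N}\Phi)$. Since $\partial_x=w_2\partial_{w_1}$ and $\partial_y=-w_2(w_1\partial_{w_1}+w_2\partial_{w_2})$, the entries of $A$ lie in $\C[c][[w]]$. By the Cauchy estimates they are bounded on $\{|w_1|<1/2,\ |w_2|R(c)<1/4\}$.

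In the coordinates $w$, the map $f$ is regular at the origin and fixes it. Differentiating $G\circ f=dG$ gives
\begin{equation}\label{mahler}
A=(A\circ f)\,M,\qquad M=\begin{pmatrix}1&0\\0&d^{-1}J\end{pmatrix},
\end{equation}
where $J$ is the Jacobian matrix of $(z,c)\mapsto(f_c(z),c)$. The matrix $M$ has polynomial entries and is invertible at every point of $\Pc$.

\begin{lem}\label{functional}
Let $K\supset\C$ be algebraically closed, and specialize $c$ to a point of $\Hc(K)$. Then the entries of $A$, viewed in $K[[w]]$, are linearly independent over $\overline{K(w)}$.
\end{lem}

\begin{proof}
\textbf{Step 1: Reduction to polynomial coefficients.}
Composition with $f$ is injective on $K[[w]]$. Indeed, the Jacobian determinant of $f$ in the coordinates $w$ is not the zero series, so the kernel is a proper ideal stable under differentiation. Extend $f^*$ to an endomorphism $\varsigma$ of an algebraic closure of $\mathrm{Frac}\,K[[w]]$. It restricts to automorphisms of $K(w)=K(x,y)$ and of $\overline{K(w)}$.

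Let $E$ be the space of column vectors $u$ over $\overline{K(w)}$ with $Au=0$. By \eqref{mahler}, $\varsigma(E)=ME$. So $\varsigma$ restricts to an automorphism of the field of definition of $E$, which is a finite extension of $K(x,y)$. By Lemma~\ref{noinv}(3), $E$ is defined over $K(x,y)$. It suffices to show that a vector $u\in E$ with entries in $K[x,y]$ is zero.

\textbf{Step 2: Polynomial coefficients.}
Write the relation as $u_0+\xi\Phi=0$. Here $\xi$ is a combination of $\partial_x,\partial_y,\partial_{c_j}$ with coefficients in $K[x,y]$, and we differentiate before specializing $c$.

Consider the $w_2$-adic order. On a nonzero polynomial in $x,y$ it equals minus the degree, and $\xi$ lowers it by a bounded amount. Since $p_i$ has no term of degree $d_i-1$, for $i\geq2$ the order of $U_i-1$ is at least $2e_i-e_{i-1}\geq\frac32e_i$. Hence
\[
\Phi-e_i^{-1}\log x_i=\sum_{j\geq i}e_{j+1}^{-1}\log U_j
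\]
has order at least $\frac32e_i$. Apply $\xi$ and multiply by $e_ix_i$. We find that the polynomial $\xi x_i+e_iu_0x_i$ has order at least $\frac12e_i-O(1)$. Therefore $\xi x_i=-e_iu_0x_i$ for all large $i$.

Applying $\xi$ to \eqref{rec} now gives
\[
\big((e_{i+1}-e_{i-1})\delta_iu_0+\xi\delta_i\big)x_{i-1}
=(\xi p_i)(x_i)+u_0\big(e_{i+1}p_i(x_i)-e_ix_ip_i'(x_i)\big),
\]
where $\xi p_i$ is obtained by applying $\xi$ to the coefficients of $p_i$. This is a linear relation between $x_{i-1},1,x_i,x_i^2,\dots$ with coefficients of bounded degree. The degrees of these polynomials differ pairwise by at least $e_{i-1}$, so all the coefficients vanish for large $i$.

Comparing the coefficients of $x_{i-1}$ for the indices $i$ and $i+q$ gives $u_0=0$. Then $\xi\delta_i=0$ and $\xi p_i=0$ for all $i$, so $\xi$ is a vector field on $\A^2$. It kills the coordinate system $(x_i,x_{i+1})$ for large $i$, hence $\xi=0$.
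\end{proof}

\begin{lem}\label{tensor}
Let $A^1,\dots,A^k$ be vectors as in Lemma~\ref{functional}, in disjoint sets of variables. The entries of $A^1\otimes\dots\otimes A^k$ are linearly independent over the field of algebraic functions of all the variables.
\end{lem}

\begin{proof}
We use induction on $k$. Let $w$ be the variables of $A^1$ and $w'$ those of $A'=A^2\otimes\dots\otimes A^k$. The fields $L=\mathrm{Frac}\,K[[w]]$ and $L'=\mathrm{Frac}\,K[[w']]$ are linearly disjoint over $K$. So $\overline L$ and $\overline{L'(w)}$ are algebraically independent over the algebraically closed field $\overline{K(w)}$, hence linearly disjoint over it. The entries of $A^1$ thus remain independent over $\overline{L'(w)}$. Symmetrically, those of $A'$ remain independent over $\overline{L(w')}$.

Suppose $\sum u_{ij}A^1_iA'_j=0$ with $u_{ij}\in\overline{K(w,w')}$. The first fact gives $\sum_ju_{ij}A'_j=0$ for each $i$, and the second gives $u_{ij}=0$.
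\end{proof}

\subsection{From functions to values}
Let $t\in F$ be a local parameter at $p$, and let $w$ now denote $m\geq1$ variables. Call $A\in F[[w]]$ \emph{convergent} if, for some $\kappa\geq0$, the series $t^\kappa A(t^\kappa w)$ defines a holomorphic function of $(t,w)$ near the origin. Convergent series form a ring containing $F[w]$. Suppose such a series has no term of degree less than $T$, and evaluate it at a point of $F^m$ whose coordinates vanish at $p$ to order at least $H>\kappa$. The result is a meromorphic germ of order at least $T(H-\kappa)-\kappa$.

\begin{lem}\label{lifting}
Let $A_1,\dots,A_r\in F[[w]]$ be convergent and linearly independent over $\overline{F(w)}$. Let $w^{(n)}\in F^m$ be a Zariski dense sequence, and let $u^{(n)}\in F^r\setminus\{0\}$. Assume that for some $H_n\to\infty$,
\[
\ord_pw^{(n)}\geq H_n\qquad\text{and}\qquad\hgt(w^{(n)},u^{(n)})=O(H_n).
\]
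Then $\sum_iu_i^{(n)}A_i(w^{(n)})\neq0$ for infinitely many $n$.
\end{lem}

\begin{proof}
Suppose the sum vanishes for all large $n$. Multiplying $u^{(n)}$ by a power of $t$, we may assume that $\ord_pu^{(n)}\geq H_n$ and $\hgt(w^{(n)},u^{(n)})\leq CH_n$, with $C$ an integer.

Consider the closure of the points $(w^{(n)},[u^{(n)}])$ in $\A^m_F\times\PP^{r-1}_F$. Let $W$ be a component dominating $\A^m$, and discard the terms outside $W$. The remaining terms are dense in $W$. Let $\Rc=F[w,u]/\mathfrak p=\bigoplus_j\Rc_j$ be the coordinate ring of $W$, graded by the degree in $u$, and let $\nu=\dim\Rc$. Its completion at $\mathfrak n=(w,u)$ is
\[
\widehat\Rc=\prod_j\Rc_j\otimes_{F[w]}F[[w]].
\]

\textbf{Step 1: The element $\ell=\sum A_iu_i$ is not a zero divisor in $\widehat\Rc$.}
Let $\overline L$ be an algebraic closure of $\mathrm{Frac}\,F[[w]]$. Each $\Rc_j$ is a finitely generated torsion-free $F[w]$-module, so it embeds in a free one. By flatness, $\Rc_j\otimes F[[w]]$ embeds in $\Rc_j\otimes\overline L$. Since $\ell$ is homogeneous, it suffices to work in $\Rc\otimes_{F[w]}\overline L$.

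This ring is reduced. The irreducible components of its spectrum have positive dimension and are defined over $\overline{F(w)}$. So each of them has a nonzero point with coordinates in $\overline{F(w)}$. By hypothesis $\ell$ does not vanish at such a point, which proves the claim.

\textbf{Step 2: An auxiliary polynomial.}
By Step 1, $\dim_F\widehat\Rc/(\ell,\mathfrak n^T)=O(T^{\nu-1})$. The polynomials of degree at most $k$ span a subspace of $\Rc$ of dimension at least $k^\nu/\nu!$. Take $T=(C+1)k$ with $k$ large. We obtain $Q\in F[w,u]\setminus\mathfrak p$ of degree at most $k$ whose image lies in $(\ell,\mathfrak n^T)$. We may take $Q$ homogeneous in $u$.

After truncating, $Q=Q_1+\ell Q_2+Q_3$, where $Q_1\in\mathfrak p$, $Q_2$ is a polynomial, and $Q_3$ is convergent with no term of degree less than $T$. So the rational function
\[
Q(w^{(n)},u^{(n)})=Q_3(w^{(n)},u^{(n)})
\]
vanishes at $p$ to order at least $(C+1)kH_n-O(1)$. It has at most $CkH_n+O(1)$ poles, hence it is zero for large $n$. By density $Q\in\mathfrak p$, a contradiction.
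\end{proof}

\begin{proof}[Proof of Theorem~\ref{independence}]
Let $A^i$ and $M^i$ be the objects in \eqref{mahler} for $f_i$. Since $R(c(t))$ grows at most like a power of $|t|^{-1}$, the entries of $A^i$ are convergent. Iterating the functional equation gives, for large $n$,
\[
\nabla_{\ba_i}=A^i(f_i^n(a_i))\,M^i_n,\qquad M^i_n=M^i(f_i^{n-1}(a_i))\cdots M^i(a_i).
\]
The matrix $M^i_n$ is invertible over $F$, and $\hgt(M_n^i)=O(\lambda_i^n)$ with $\lambda_i=\deg f_i$.

Suppose $(\bigotimes\nabla_{\ba_i})u=0$ for a nonzero vector $u$ over $F$. For $\bn\in I_C$, put $u^{(\bn)}=(\bigotimes M^i_{n_i})u$, and let $w^{(\bn)}$ be the $w$-coordinates of $\bff^\bn(a)$. Then
\[
\Big(\bigotimes A^i\Big)(w^{(\bn)})\,u^{(\bn)}=0
\]
for all but finitely many $\bn$. For $C$ large, the $w^{(\bn)}$ are Zariski dense by Proposition~\ref{density}. All the pairs escape at $p$, so $\ord_pw^{(\bn)}$ is at least a fixed positive multiple of $\min\lambda_i^{n_i}$. The heights are $O(\max\lambda_i^{n_i})$. This contradicts Lemmas~\ref{tensor} (with $K=\overline F$) and~\ref{lifting}.
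\end{proof}

\subsection{First consequences}
An escaping pair is non-constant. So the chain rule and the cases $k=1,2$ of Theorem~\ref{independence} give the following.

\begin{cor}\label{rigid}
Let $\ba\in\Pc(F)$ escape at $p$.
\begin{enumerate}
\item The germ of $\partial G_\ba$ at $p$ is not that of a rational $1$-form.
\item If $\xi$ is a rational section of $\ba^*T\Pc$ with $\partial G(\xi)=0$ near $p$, then $\xi=0$.
\item If $\bb$ escapes at $p$ and $G_\bb/G_\ba$ is constant near $p$, then $\ba$ and $\bb$ are related.
\end{enumerate}
\end{cor}

\begin{lem}\label{zeros}
Let $\ba=(f,a)$ be active and let $Q\in F[x,y]$ be non-constant. There are $n_j\to\infty$ and pairwise distinct $t_j\in\Lambda$ such that $Q(f^{n_j}(a))$ vanishes at $t_j$.
\end{lem}

\begin{proof}
Otherwise the functions $Q_n=Q(f^n(a))$, for $n$ large, have all their zeros and poles in a fixed finite set. The forms $\mathrm dQ_n/Q_n$ then lie in a finite-dimensional space.

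Let $\ba$ escape at $p$, and put $y_n=x_{qn+1}(a)$. With the notation of Lemma~\ref{noinv}(1),
\[
Q_{n_0+n}=\gamma y_n^e(1+\epsilon_n)\qquad\text{and}\qquad \Phi(f^n(a))=\log y_n+\epsilon_n',
\]
where the orders of $\epsilon_n$ and $\epsilon'_n$ at $p$ tend to infinity. So the forms
\[
\frac1{ed^n}\left(\frac{\mathrm dQ_{n_0+n}}{Q_{n_0+n}}-\frac{\mathrm d\gamma}{\gamma}\right)
\]
converge $t$-adically to $2\partial G_\ba$. They lie in a finite-dimensional space, whose nonzero elements have bounded order at $p$. Hence the sequence is eventually constant, contradicting Corollary~\ref{rigid}(1).
\end{proof}

\section{Non-degeneracy of families of curves}\label{sect:nondeg}

\subsection{A common escaping branch}
A \emph{pair over a variety $Y$} is a morphism from $Y$ to some space $\Pc$. A \emph{branch} of $Y$ is a morphism $\Lambda\to Y$ from a complex curve, together with a point $p\in\overline\Lambda$. A pair \emph{escapes along} the branch if its pullback escapes at $p$.

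\begin{lem}\label{common}
Let $\ba_1,\ba_2$ be pairs over a smooth irreducible affine complex surface $Y$, each escaping along some branch. If the map $(\ba_1,\ba_2)$ is generically finite onto its image, then both pairs escape along a common branch.
\end{lem}

\begin{proof}
Suppose there is no such branch. Write $\ba_i=(f_i,a_i)$ and $\lambda_i=\deg f_i$.

\textbf{Step 1: Two nef divisors.}
Let $\overline Y$ be a smooth compactification with simple normal crossing boundary. Let $P_{i,n}$ be the polar divisor of a general linear combination of the coordinates of $f_i^n(a_i)$. It is nef, being linearly equivalent to an effective divisor with which it shares no component.

Apply Sect.~\ref{sect:green} to the valuation of a boundary component $E$. The coefficient of $E$ in $P_{i,n}$ is either bounded, or eventually a fixed positive rational multiple of $\lambda_i^n$. In the second case, \eqref{escape} shows that $\ba_i$ escapes along every branch centered at a general point of $E$.

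Thus $D_i=\lim\lambda_i^{-n}P_{i,n}$ is an effective nef $\Q$-divisor, and $D_1,D_2$ have no common component. Also $D_i\neq0$, since otherwise the $P_{i,n}$ would be bounded and $\ba_i$ would escape along no branch.

\textbf{Step 2: Making them disjoint.}
Blow up all the points of $D_1\cap D_2$, form the divisors $D_i$ of the new compactification, and repeat. The new $D_i$ pushes forward to the old one and is at most its pullback. In particular $D_i^2$ never increases.

Let $(m_1,m_2)$ be the coefficients of the two components meeting at an intersection point. The exceptional curve lies in at most one of the new divisors. If it lies in neither, no intersection point remains above our point. If it lies in $D_1$, say, exactly one remains. Its coefficients are $(m_1',m_2)$ with $m_1'\leq m_1$, and this blow-up lowers $D_2^2$ by $m_2^2$.

Since $D_i^2\geq0$ at every stage, along an infinite chain of intersection points $\min\{m_1,m_2\}\to0$, while $m_1$ and $m_2$ stay bounded. Whether or not the process stops, $D_1\cdot D_2$ therefore tends to $0$.

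Choose $\alpha\in\Q_{>0}$ such that $Z=D_1-\alpha D_2$ is orthogonal to an ample class on the first model. There $Z^2\leq0$ by the Hodge index theorem. Along the process $Z^2$ does not increase, and it drops unless the new $Z$ is the pullback of the old one. But $Z^2\geq-2\alpha D_1\cdot D_2\to0$. So $Z^2=0$ throughout, and $Z$ is always the pullback of one numerically trivial $\Q$-divisor. Its coefficients have bounded denominators, which excludes infinite chains. We may thus assume that $D_1\cap D_2=\emptyset$ and that $Z$ is numerically trivial.

\textbf{Step 3: A common foliation.}
By the $\ddc$-lemma, there is a pluriharmonic function $H$ on $\overline Y\setminus(D_1\cup D_2)$ with logarithmic singularities, tending to $+\infty$ at $D_1$ and to $-\infty$ at $D_2$. Then $\eta=\partial H$ is a nonzero rational $1$-form. Let $\chi\geq0$ be a test function on $\mathbb R$. The form $\omega=\chi(H)\sqrt{-1}\,\eta\wedge\bar\eta$ is smooth, closed and semipositive on $\overline Y$, and it vanishes near $D_1\cup D_2$.

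Fix $i$ and $\kappa>0$, and put $g_n=\max\{\lambda_i^{-n}\log^+\|f_i^n(a_i)\|,\kappa\}$. The current $\ddc g_n+\lambda_i^{-n}[P_{i,n}]$ is positive on $\overline Y$, so
\[
\int_Y\ddc g_n\wedge\omega\leq\lambda_i^{-n}\int_{P_{i,n}}\omega\longrightarrow\int_{D_i}\omega=0.
\]
Hence $\ddc\max\{G_{\ba_i},\kappa\}\wedge\omega=0$ for all $\kappa$ and $\chi$. It follows that $\partial G_{\ba_i}\wedge\eta=0$ on $\{G_{\ba_i}>0\}$. Otherwise $G_{\ba_i}$ and $H$ would be the real parts of two local coordinates near some point, and this measure would be nonzero for suitable $\kappa,\chi$.

Let $\xi\neq0$ be a rational vector field with $\eta(\xi)=0$. Then $\partial G_{\ba_i}(\xi)=0$ on $\{G_{\ba_i}>0\}$. On a general hyperplane section of $\overline Y$, the pair $\ba_i$ escapes at the points of $D_i$, so Corollary~\ref{rigid}(2) gives $\mathrm d\ba_i(\xi)=0$ there. Thus $\mathrm d\ba_1(\xi)$ and $\mathrm d\ba_2(\xi)$ vanish identically, contradicting generic finiteness.
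\end{proof}

\subsection{Fibered powers}
By a \emph{family of curves} we mean a smooth surjective morphism $\X\to S$ of smooth irreducible affine varieties over $\Qbar$ whose geometric fibers are irreducible curves. Put $r=\dim S$, and let $\X^{[m]}$ be the $m$-th fibered power. A complex point of an irreducible variety over $\Qbar$ is \emph{generic} if it lies on no proper subvariety defined over $\Qbar$.

We consider two pairs $\ba\colon\X\to\Pc$ and $\bb\colon\X\to\Pc'$, defined over $\Qbar$, such that:
\begin{itemize}
\item[(H1)] on the fiber over a generic point of $S$, they are active and unrelated;
\item[(H2)] for some $m\geq1$, the induced map $\X^{[m]}\to(\Pc\times\Pc')^m$ is generically finite onto its image.
\end{itemize}
Condition (H1) does not depend on the choice of the generic point.

The variety $\X^{[r]}$ has dimension $2r$. It carries $2r$ pairs, namely the pullbacks of $\ba$ and $\bb$ by the projections $\mathrm{pr}_j$. Let $u_1,\dots,u_{2r}$ be their Green functions.

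\begin{prop}\label{nondeg}
Assume \textup{(H1)}, \textup{(H2)} and $r\geq1$. There is a point of $\X^{[r]}(\C)$ at which all the $u_i$ are positive and $\partial u_1\wedge\dots\wedge\partial u_{2r}\neq0$.
\end{prop}

\begin{proof}
\textbf{Step 1: An algebraic Jacobian.}
Fix a generic $s\in S(\C)$ and a nonzero rational vector field $\theta$ on $\X_s$. Lift each $v\in T_sS$, linearly in $v$, to a rational section $\xi_v$ of $T\X|_{\X_s}$. For a coordinate $\phi$ of $\ba$, a coordinate $\phi'$ of $\bb$ and a general $x\in\X_s$, consider the linear form
\[
v\longmapsto(\mathrm d\phi\wedge\mathrm d\phi')(\theta,\xi_v)(x).
\]
We claim that these forms span $T_s^*S$. If they all kill $v$, then
\[
\mathrm d\ba(\theta)\otimes\mathrm d\bb(\xi_v)=\mathrm d\ba(\xi_v)\otimes\mathrm d\bb(\theta).
\]
Both $\mathrm d\ba(\theta)$ and $\mathrm d\bb(\theta)$ are nonzero by (H1). So for some rational function $\mu$, the lift $\xi_v-\mu\theta$ is killed by $\mathrm d(\ba,\bb)$. At a general point of $\X_s^m$, the vector $v$ therefore lifts to the kernel of the differential of the map in (H2). This differential is injective there because $s$ is generic. Hence $v=0$, proving the claim.

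Choose $r$ of these forms making a basis, given by $(\phi_j,\phi_j',x_j)$. Then
\begin{equation}\label{jacobian}
\bigwedge_{j=1}^r\mathrm{pr}_j^*(\mathrm d\phi_j\wedge\mathrm d\phi_j')\neq0\quad\text{at }(x_1,\dots,x_r).
\end{equation}

\textbf{Step 2: A generic branch along which all the pairs escape.}
Let $Y$ be the preimage in $\X$ of a smooth irreducible affine complex curve through $s$. By the claim, $(\ba,\bb)$ is generically finite on $Y$. Each pair escapes along a branch of $\X_s\subset Y$ by Lemma~\ref{northcott}. So Lemma~\ref{common} gives a branch of $\X$ along which both escape. All $2r$ pairs escape along its diagonal image in $\X^{[r]}$.

By \eqref{escape}, this is witnessed by the vanishing of finitely many rational functions. Choose a projective birational model of $\X^{[r]}$ on which these functions become morphisms to $\PP^1$ and to which the branch lifts. They all vanish at the center of the branch. Join this center to a generic point of $\X^{[r]}$ by an irreducible curve. We obtain a branch $(\Lambda,p)$ along which all $2r$ pairs escape, and such that $\Qbar(\X^{[r]})$ embeds in $F=\C(\Lambda)$.

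\textbf{Step 3: Conclusion.}
The $2r$ pairs are pairwise unrelated over $F$. Indeed, this can be tested over any field containing $\Qbar(\X^{[r]})$. For two pairs coming from the same factor it is (H1). For pairs coming from different factors, take a curve through a generic point along which only one of the two coordinates moves. On it one pair is constant and the other escapes somewhere, so they are unrelated.

Evaluate $\bigwedge\partial u_i$ along $\Lambda$, near $p$, on a rational frame of $T\X^{[r]}$ defined over $\Qbar$. By the chain rule, we get an $F$-linear combination of the entries of the tensor product in Theorem~\ref{independence}. Up to a constant factor, its coefficients are the Jacobian determinants of $2r$ coordinate functions, one from each pair. One of them is nonzero by \eqref{jacobian}. So the combination does not vanish identically.
\end{proof}

\section{Equidistribution and a uniform height gap}\label{sect:equi}

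\subsection{Adelic line bundles on quasi-projective varieties}
Let $Y$ be a smooth, geometrically irreducible affine variety of dimension $m\geq1$ over a number field embedded in $\C$. A pair $\ba=(f,a)$ over $Y$ has a Green function $G_\ba$ at every place. The associated height is $h_\ba=\hat h_f^+(a)$.

Call a collection $g=(g_v)_v$ \emph{admissible} if it is obtained by sums, maxima and positive rational multiples from such Green functions and from non-negative constants placed at the archimedean places. We write $h_g$ for its height, and also $g$ for the function on $Y(\C)$.

Replace each $G_\ba$ in $g$ by $d^{-n}\log^+\|f^n(a)\|$. The result has the form
\[
k^{-1}\log\max_j(\kappa_{j,v}|\phi_j|_v),
\]
where the $\phi_j$ are regular on a fixed integral model of $Y$, one of them is $1$, and the weights $\kappa_{j,v}\geq1$ equal $1$ at the finite places. This is the Green function of a nef model $\Q$-divisor. By \eqref{approx}, these divisors form a Cauchy sequence for the boundary topology of \cite{YZ}. So $g$ defines a strongly nef adelic line bundle on $Y$ (compare \cite[\S3]{AZ}). The results of Yuan and Zhang then read as follows.

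\begin{thm}[{\cite[\S5.3, Theorem 5.4.3, Lemma 5.4.4]{YZ}}]\label{YZthm}
Let $g$ be admissible, and put $\mu_g=(\ddc g)^m$ on $Y(\C)$.
\begin{enumerate}
\item The mass of $\mu_g$ is the degree of the underlying geometric line bundle. In particular, it does not depend on the archimedean constants occurring in $g$.
\item Suppose $\mu_g\neq0$, and let $h$ be the Weil height of a morphism from $Y$ to a projective space. There are $\varepsilon,C>0$ such that $h_g\geq\varepsilon h-C$ on a dense Zariski open subset.
\item Suppose $\mu_g\neq0$. Let $y_n\in Y(\Qbar)$ be a generic sequence, meaning that each proper subvariety contains only finitely many terms. If $h_g(y_n)\to0$, then the Galois orbits of the $y_n$ equidistribute to $\mu_g/\mu_g(Y(\C))$.
\end{enumerate}
\end{thm}

In (3), the height of $Y$ vanishes by nefness and the fundamental inequality, so the sequence is small in the sense of \cite{YZ}. Since all the $g_v$ are non-negative, the averages of $g$ over the Galois orbits tend to $0$. Hence in that situation $g$ vanishes on the support of $\mu_g$.

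\subsection{The height gap}

\begin{prop}\label{gap}
Let $\X\to S$ be a family of curves with two pairs satisfying \textup{(H1)} and \textup{(H2)}. Let $h$ be the Weil height of a morphism from $S$ to a projective space. There are a dense open set $S^0\subset S$ and constants $B,\varepsilon>0$ such that:
\begin{enumerate}
\item for $s\in S^0(\Qbar)$, at most $B$ points of $\X_s(\Qbar)$ satisfy $h_\ba+h_\bb\leq\varepsilon\max\{1,h(s)\}$;
\item for $s\in S^0(\C)$, both pairs are periodic at no more than $B$ points of $\X_s(\C)$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1: The measures.}
Put $u=\sum u_i$ and $\nu=(\ddc u)^{2r}$ on $\X^{[r]}$. If $r=0$, take $u=0$ and let $\nu$ be the Dirac mass on the point $S$. If $r\geq1$, let $\kappa_i$ be the value of $u_i$ at the point given by Proposition~\ref{nondeg}. Near that point, $\sum\max\{u_i,\kappa_i\}$ equals a constant plus $\sum\max\{\operatorname{Re}z_i,0\}$ in suitable local coordinates. So its Monge--Amp\`ere measure is nonzero, and $\nu\neq0$ by Theorem~\ref{YZthm}(1). Since $u$ is continuous, $\nu$ charges no proper subvariety. Thus $\nu$-almost every point is generic.

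Let $Y=\X^{[r+1]}$, and let $\varpi\colon Y\to\X^{[r]}$ forget the last factor. Let $G_1,G_2$ be the Green functions of $\ba,\bb$ on that factor. Let $g$ be $G_1$, $G_2$, or $\max\{G_1,\beta G_2\}$ with $\beta\in\Q_{>0}$. Expanding and slicing,
\begin{equation}\label{slice}
\mu_{u+g}\ \geq\ (2r+1)\,\ddc g\wedge\varpi^*\nu\ =\ (2r+1)\int\ddc(g|_{Y_x})\,\mathrm d\nu(x).
\end{equation}
Equality holds for $g=G_i$, because $(\ddc G_i)^2=0$. Indeed, for $\kappa>0$ the function $\max\{G_i,\kappa\}$ depends locally on a single holomorphic function, and we may let $\kappa\to0$.

On a generic fiber, $G_i$ is non-negative and unbounded by Lemma~\ref{northcott}. It is therefore not harmonic on this affine curve. So $\mu_{u+G_i}\neq0$.

\textbf{Step 2: No generic sequence in $Y$ has $h_{u+G_1+G_2}\to0$.}
Along such a sequence, $h_{u+g}\to0$ for all the functions $g$ above. By Theorem~\ref{YZthm}(3), $\mu_{u+G_1}=\alpha\mu_{u+G_2}$ for some $\alpha>0$, and each $g$ vanishes on the support of $\mu_{u+g}$. By \eqref{slice}, these properties pass to $\nu$-almost every fiber. So there is a generic $s\in S(\C)$ such that, on $\X_s$:
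\begin{itemize}
\item[(a)] $H=G_1-\alpha G_2$ is harmonic;
\item[(b)] for all $\beta\in\Q_{>0}$, the function $\max\{G_1,\beta G_2\}$ is harmonic where it is positive.
\end{itemize}
By (b), $G_1-\beta G_2$ cannot change sign on a disk where $G_1G_2>0$. So $G_2/G_1$ is locally constant on $\{G_1G_2>0\}$.

Let $\ba$ escape at a point $p$ of the compactification of $\X_s$. On a punctured disk around $p$, the function $G_2/G_1$ is continuous, and locally constant where it is nonzero. Hence it is constant.

If this constant is positive, then $\bb$ also escapes at $p$ by Sect.~\ref{sect:escape}, and Corollary~\ref{rigid}(3) contradicts (H1). If it is zero, then $\partial G_1=\partial H$ near $p$. But $H$ is harmonic on $\X_s$, with at most logarithmic growth by \eqref{approx}, so $\partial H$ is a rational form. This contradicts Corollary~\ref{rigid}(1).

\textbf{Step 3: Counting.}
By Step 2, $h_{u+G_1+G_2}$ has a positive lower bound on a dense open subset of $Y$. Combine this with Theorem~\ref{YZthm}(2). We get $\varepsilon>0$ and a nonzero regular function $Q$ on $Y$ such that
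\[
\sum_{j=1}^{r+1}(h_\ba+h_\bb)(x_j)>(r+1)\,\varepsilon\max\{1,h(s)\}
\]
whenever $x_1,\dots,x_{r+1}\in\X_s(\Qbar)$ and $Q(x_1,\dots,x_{r+1})\neq0$.

Let $S^0$ be the image of $\{Q\neq0\}$ in $S$. By B\'ezout's theorem there is $B$ such that, once $s$ and all but one of the $x_j$ are fixed, $Q$ either vanishes identically in the remaining variable or has at most $B$ zeros. Let $\Sigma$ be the set counted in (1). Then $Q$ vanishes on $\Sigma^{r+1}$. If $\#\Sigma>B$, freeing the variables one at a time shows that $Q$ vanishes on $\X_s^{r+1}$, so $s\notin S^0$. This proves (1).

For (2), fix $n\geq1$. Consider the set of $s\in S^0$ whose fiber has $B+1$ distinct points at which both pairs have period dividing $n$. It is constructible over $\Qbar$. By (1) it has no algebraic point, so it is empty.
\end{proof}

\section{Proofs of main theorems}\label{sect:proofs}

\subsection{Symmetric pairs without a reflection}
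For a symmetric pair, the forward and backward orbits are related, so Proposition~\ref{gap} does not apply to them. When there is no reversing reflection, a parity argument supplies another marked point to use in place of the backward orbit.

\begin{lem}\label{parity}
Let $(f,\sigma)$ be an active pair over $\Lambda$, and let $\tau$ be a reversing involution that fixes $\sigma$ and is conjugate to $-\mathrm{id}$.
\begin{enumerate}
\item The group $\Gamma_f$ acts faithfully on the axis of $f$. It is infinite dihedral, generated by $\tau$ and another reversing involution $\rho$.
\item Suppose $\rho$ is also conjugate to $-\mathrm{id}$, with fixed point $\sigma'$. In every specialization in which $\tau$ and $\rho$ remain conjugate to $-\mathrm{id}$, the point $\sigma$ is periodic if and only if $\sigma'$ is. Moreover $(f,\sigma')$ is active and unrelated to $(f,\sigma)$.
\end{enumerate}
\end{lem}

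\begin{proof}
(1) Suppose the finite kernel in (F2) is non-trivial. Its fixed locus is $\Gamma_f$-invariant, and is a point or a curve by (F3). It is not a curve by Lemma~\ref{noinv}(2). So it is a point fixed by $\tau$ and by $f$. This point must be $\sigma$, which is not periodic, a contradiction. Thus $\Gamma_f$ acts faithfully on a simplicial line, $f$ acts by a translation, and $\tau$ reverses the orientation. The assertion follows.

(2) If $\sigma$ becomes periodic, its $\Gamma_f$-orbit is finite. The involution $\tau$ has exactly one fixed point in this orbit, so the orbit has odd cardinality. Hence $\rho$ has a fixed point in it, which must be $\sigma'$. So $\sigma'$ is periodic. The converse is proved in the same way.

In particular $(f,\sigma')$ is not periodic. If it were constant, then $f$ would be constant, hence so would $\tau\in\Gamma_f$ and $\sigma$. So $(f,\sigma')$ is active.

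Finally, suppose $\varphi$ relates $(f,\sigma)$ to $(f,\sigma')$. Then $\varphi\in\Gamma_f$, and both $\varphi\tau\varphi^{-1}$ and $\rho$ fix $\sigma'$. They are distinct, because the two generating involutions of an infinite dihedral group are not conjugate. Their product has infinite order and fixes $\sigma'$. By (F2), $\sigma'$ is periodic, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{MainUniform}}\label{sect:proofuniform}
The Chow points of the irreducible curves of degree at most $D$ in $\Pc$ form a constructible set over $\Qbar$. By Noetherian induction, it suffices to take an irreducible $\Qbar$-subvariety $S$ of this set and to prove both statements over a dense open subset of $S$. Let $\X\to S$ be the tautological family and $\ba=(f,\sigma)$ its tautological pair.

We may replace $\X$ and $S$ by generically finite covers and by dense open subsets. Indeed, after shrinking the base, each new fiber covers all but a bounded number of points of the corresponding old fiber. So we may assume that $\X\to S$ is a family of curves in the sense of Section~\ref{sect:nondeg}. We may also assume that any finitely many points and automorphisms algebraic over $\Qbar(\X)$ are defined over $\X$.

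Two distinct irreducible curves of degree at most $D$ have at most $D^2$ common points. Hence (H2) holds with $m=D^2+1$, whatever the second pair is. If the generic fiber is periodic, symmetric or special, then so are all complex fibers over a dense open subset of $S$, since the defining identities specialize. There are three cases.

\emph{The generic fiber is special.} Then there is nothing to prove.

\emph{The generic fiber is neither periodic nor symmetric.} Let $\bb$ be a normal form of $(f^{-1},\sigma)$, obtained by exchanging and rescaling the coordinates. Then $h_\ba+h_\bb=\hat h_f(\sigma)$. Condition (H1) holds by Lemma~\ref{symrel}, and Proposition~\ref{gap} gives (1) and (2).

\emph{The generic fiber is symmetric and not special.} Only (1) needs a proof. All reversing involutions are conjugate to $-\mathrm{id}$, so Lemma~\ref{parity} applies. The elements of $\Gamma_f$ are algebraic over $\Qbar(\X)$. We may thus assume that $\tau$, $\rho$ and their linearizations are defined over $\X$. Put $\bb=(f,\sigma')$. Then (H1) holds, and $\bb$ is periodic at every point of $\X(\C)$ at which $\ba$ is. Proposition~\ref{gap}(2) gives (1). \qed

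\subsection{Proof of Theorem~\ref{MainMM}}
After a finite base change and a conjugation, the pair is a non-constant morphism $\Lambda\to\Pc$. If it is not special, apply Theorem~\ref{MainUniform}(1) to the closure of its image.

For the converse we use two involutions, as in \cite[Proposition 7.1]{DF} and \cite[Theorem D]{HK}. We may assume that the pair is special and not periodic. Let $\tau$ be a reversing involution fixing $\sigma$, and let $\rho$ be a reversing reflection with fixed curve $\{Q=0\}$. After a base change, and after replacing $f$ by an iterate, these are defined over $\Lambda$ and both involutions conjugate $f$ to $f^{-1}$. Then $\tau\rho$ commutes with $f$, and by (F2) we have $(\tau\rho)^k=f^l$ for some $k\geq1$ and $l\in\Z$.

Take $n_j$ and $t_j$ as in Lemma~\ref{zeros}. At $t_j$, the marked point is fixed by $\tau$ and by $f^{-n_j}\rho f^{n_j}=\rho f^{2n_j}$. So it is fixed by
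\[
(\tau\rho f^{2n_j})^k=f^{l+2kn_j}.
\]
It is therefore periodic for all large $j$. \qed

\subsection{Proof of Theorem~\ref{MainBog}}
Conjugating by $\varphi$ changes $\hat h^\pm$ by a factor between $1/\deg\varphi$ and $\deg\varphi$. So we may again assume that $\ba=(f,\sigma)$ is in normal form. If it is neither periodic nor symmetric, apply Theorem~\ref{MainUniform}(2). The periodic case is clear.

Suppose $\ba$ is not periodic and $\sigma$ is fixed by a reversing involution $\tau$. Then $\hat h^-_{f_t}(\sigma(t))\leq\deg(\tau)\,h_\ba(t)$ for all but finitely many $t$. Apply Lemma~\ref{zeros} with $Q=y$. For large $j$ the parameter $t_j$ is algebraic, and $f_{t_j}^{n_j}(\sigma(t_j))$ lies outside $V^+$ at every place. Summing \eqref{outside} and \eqref{approx} over the places gives
\[
h_\ba(t_j)\leq Cd^{-n_j}\big(h(\ba(t_j))+1\big).
\]
Since $\ddc G_\ba\neq0$, Theorem~\ref{YZthm}(2) gives $h_\ba(t_j)\geq\varepsilon h(\ba(t_j))-C'$. So $h(\ba(t_j))$ is bounded, and $h_\ba(t_j)\to0$. \qed

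\subsection{Proofs of Theorem~\ref{MainTwo} and Corollary~\ref{MainCurve}}
For the theorem, put both pairs in normal form, and let $X\subset\Pc\times\Pc'$ be the closure of their joint image. Let $S$ be the $\Qbar$-Zariski closure of the Chow point of $X$. It is a point if the data are algebraic. As in Sect.~\ref{sect:proofuniform}, we obtain a family of curves satisfying (H1) and (H2), whose fiber over a generic point covers all but finitely many points of $X$. Proposition~\ref{gap} gives both assertions.

For the corollary, (F1) reduces us to $f$ in normal form, with finitely many possibilities for $(d_1,\dots,d_q)$, and to $C$ of bounded degree. The curve $\{f\}\times C$ is not periodic by Lemma~\ref{noinv}(2). Suppose it is symmetric. The involution belongs to $\Gamma_f$, so it is defined over $\C$, and it fixes $C$ pointwise. It is then a reflection with fixed curve $C$. Otherwise Theorem~\ref{MainUniform}(1) applies. \qed

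\subsection{Verification of Example~\ref{example}}\label{sect:example}
The maps $\tau$ and $\rho$ are involutions of Jacobian $1$, both reverse $f$, and $\tau$ fixes $\sigma$. In the Bass--Serre tree they fix two distinct neighbors of the vertex of the affine group, and neither fixes that vertex. So $f$ is of H\'enon type, and these three vertices lie on its axis. Applying $\rho$ and $\tau$ alternately to $\sigma$ doubles the degree in $t$ at each step. Hence the pair is neither periodic nor isotrivial.

By Lemma~\ref{parity}(1), $\Gamma_f$ acts faithfully on the axis, and it inverts no edge. So either $\Gamma_f=\langle\tau,\rho\rangle$, in which case all its elements have Jacobian $1$ and none is a reflection, or $\Gamma_f$ contains an affine involution $\iota$ with $\iota\tau=\rho\iota$.

Comparing first coordinates in this identity and using $\iota^2=\mathrm{id}$ gives $\iota(x,y)=(\alpha y,x/\alpha)$. The second coordinates then agree exactly when $\alpha^3=1$ and $\zeta=1/\alpha$. In that case $\iota$ is a reversing reflection. So the pair is special if and only if $\zeta^3=1$, and Theorem~\ref{MainMM} concludes. \qed

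\end{document}
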